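\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{question}{Question}
\newtheorem*{theononumber}{Theorem}
\newcommand{\R}{\mathbf{R}}
\newcommand{\step}[1]{\bigskip\noindent\textit{#1}}

\begin{document}
\title{The distortion of knots of bounded bridge number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\pagestyle{plain}
\begin{abstract}
We show that among knots of bounded bridge number the distortion is at least a constant times $c/\log c$, where $c$ is the crossing number. This order of growth is optimal.
\end{abstract}
\maketitle

\section{Introduction}
Gromov~\cite{GLP} proposed to measure a rectifiable simple closed curve $\gamma\subset\R^3$ by its distortion
\begin{align*}
\delta(\gamma)=\sup_{v,w\in\gamma}\frac{d_\gamma(v,w)}{|v-w|},
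\end{align*}
where $d_\gamma$ is the distance along $\gamma$. The infimum over all representatives of a tame knot $K$ is denoted by $\delta(K)$. In general $\delta(K)$ does not control the crossing number $c(K)$, since connected sums of arbitrarily many trefoils have bounded distortion~\cite{Gr}. That distortion is unbounded at all was first shown by Pardon~\cite{Pa}, who proved $\delta(T_{p,q})\geq\min(p,q)/160$ for the torus knots. Further lower bounds are due to Gromov and Guth~\cite{GG}, to Blair, Campisi, Taylor and Tomova~\cite{BCTT}, and to Vasudevan~\cite{Va}.

All these estimates stay bounded when the bridge number does. The simplest family that escapes them consists of the two-bridge knots $T_{2,q}$. Pardon expected that their distortion tends to infinity, and this is listed as open in~\cite{Va}. Gromov and Guth expected linear growth, but Studer saved a logarithm by winding one strand along a logarithmic spiral.

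\begin{theononumber}[\cite{St}]
For odd $q\geq 50$ one has $\delta(T_{2,q})\leq 7q/\log q$.
\end{theononumber}

Studer asked whether $q/\log q$ is the true order. We show that a logarithm is the most that can be saved for any family of knots of bounded bridge number.

\begin{thm}\label{main}
For every $b$ there is a constant $C_b$ such that every knot $K$ of bridge number at most $b$ satisfies
\begin{align*}
c(K)\leq C_b\,\delta(K)\log\delta(K).
\end{align*}
\end{thm}

The distortion of a knot in the cubic lattice is at most its length. Every nontrivial knot with crossing number $c$ has a lattice representative of length $O(c\log^5c)$~\cite{DEPZ}, and a two-bridge knot has one of length $O(c)$~\cite{HHKNO}. So for bounded bridge number, distortion and crossing number agree up to logarithmic factors.

\begin{cor}
There are constants $a_b>0$ and $a$ such that every nontrivial knot $K$ with bridge number at most $b$ and crossing number $c$ satisfies
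\begin{align*}
a_b\,\frac{c}{\log c}\leq\delta(K)\leq a\,c\log^5c .
\end{align*}
For two-bridge knots the upper bound can be replaced by $a\,c$.
\end{cor}

Since $c(T_{2,q})=q$, this confirms Pardon's expectation and shows that $\delta(T_{2,q})$ has order $q/\log q$. Studer's theorem shows that the logarithm in Theorem~\ref{main} is needed, and the sums of trefoils show that $C_b$ must depend on $b$.

\section{Acknowledgments}
The proof builds on several known ideas. Cutting boxes by planes that meet the curve in few points is Pardon's method~\cite{Pa}, and triangulations adapted to a knot at all scales appear in~\cite{GG}. Vasudevan~\cite{Va} points out that distortion also controls how the strands in a ball are connected inside a larger ball, a property that is essential here. Lemma~\ref{peak} is a version of the almost normal sphere argument of Rubinstein and Thompson~\cite{Th}, arranged like Newman's diamond lemma. Steps 2 and 3 are modelled on the work of Lackenby and Purcell~\cite{LP}, who carry a spine of a surface across a triangulation and cross each parallelity bundle in one move.

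\section{Proof}
In order to prove Theorem~\ref{main} we must turn a curve of distortion $D$ into a diagram with $O(D\log D)$ crossings. The curve may be tangled at arbitrarily many places and scales, so a triangulation containing it has no bound on its size. The idea is to sweep across such a triangulation by spheres that meet the knot at most $2b$ times, and to pay only for a chosen set $R$ of triangles. This gives a diagram with $O(|R|)$ crossings, at the price of Dehn twists along curves that avoid $R$ (Steps 1--3). We then find conditions under which such twists do not change the knot (Step 4), and show that $O(D\log D)$ triangles suffice to enforce them (Steps 5 and 6).

Constants in $O(\cdot)$ depend only on $b$. We work in the PL category and in general position, and homology has coefficients in $\mathbf Z/2$. Besides standard facts we use the following two results.
\begin{itemize}
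\item[(SW)] Two disjoint simple closed curves on the boundary of an orientable $3$-manifold which are freely homotopic, but not null-homotopic, bound an embedded annulus~\cite{SW}.
\item[(La)] If $K'$ is a satellite knot with companion $K$, then $c(K)\leq10^{13}c(K')$~\cite{La}.
\end{itemize}

\step{Step 1: Sweepouts.}
Let $K\subset S^3$ be a polygonal knot of bridge number at most $b$. The points of $K$ on a surface are its \emph{punctures}. A \emph{sweepout} is a finite family of disjoint spheres, transverse to $K$, that cuts $(S^3,K)$ into parts of the following kinds:
\begin{itemize}
\item balls disjoint from $K$;
\item at most $2b$ \emph{caps}, that is, balls containing one unknotted arc;
\item products $S^2\times[0,1]$ with vertical strands;
\item \emph{junctions}, that is, such products with a $2$-handle attached away from $K$.
\end{itemize}
A bridge presentation gives a sweepout. We foliate each part by spheres in the obvious way, with one singular leaf in each ball, cap and junction. The regular leaves are called \emph{levels}.

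The leaf space is a tree, in which $K$ makes a closed walk that turns back only in caps. Hence a level has at most $2b$ punctures, and the leaves that meet $K$ form a subtree with at most $2b$ ends. An unpunctured level bounds a ball disjoint from $K$. Therefore the punctured levels fall into at most $4b$ linearly ordered families, the \emph{phases}, such that two levels of a phase bound a product with vertical strands.

To \emph{twist} along a simple closed curve $g$ on a level, disjoint from $K$, means to cut along the level and reglue by a Dehn twist about $g$. This gives a new knot in $S^3$ with a sweepout. A surface disjoint from $g$ survives the operation, and its intersections with the knot and with the levels are unchanged.

A subfamily of a sweepout is called \emph{extendable}.

\begin{lem}\label{compress}
Let $F$ belong to an extendable family, and let $E$ be a disc that misses $K$ and meets the family only in $\partial E\subset F$. The family stays extendable if we add the two spheres obtained by compressing a parallel copy of $F$ along $E$.
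\end{lem}

\begin{proof}
The disc cuts a complementary component $Y$ into $Y_1$ and $Y_2$. As a manifold with strands, $Y_1$ is obtained from $Y$ by erasing the strands of $Y_2$ and filling with balls the boundary spheres of $Y$ that lie in $Y_2$. So the given decomposition of $Y$ yields one of $Y_1$, and likewise one of $Y_2$. Each cap remains a cap in only one of them. The space between $F$ and the new spheres is a junction.
\end{proof}

In particular we may push $F$ across a disc bounded by an arc on $F$ and an arc of $K$, since this is a compression that splits off a cap.

\step{Step 2: A sweepout adapted to a triangulation.}
Fix a triangulation of $S^3$ with $K$ in its $1$-skeleton. We cut $S^3$ into \emph{blocks} along an extendable family of spheres, the \emph{stations}. The first block is a regular neighbourhood of a maximal tree of the $1$-skeleton that contains all edges of $K$ but one. It is a cap, so its boundary is extendable. At each later moment, every component $Y$ of the part not yet assigned to blocks will have two properties.
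\begin{itemize}
\item[(a)] $Y$ contains no vertex and meets each tetrahedron in balls.
\item[(b)] $Y$ meets each triangle in discs, its \emph{polygons}. A polygon meets each edge in at most one interval.
\end{itemize}
These intervals are the \emph{segments} of $Y$. A polygon with $0,1,2,3$ segments is a \emph{spot}, \emph{bigon}, \emph{rectangle}, \emph{hexagon} respectively. A \emph{sheet} is a component of the union of all segments and rectangles. A \emph{leg} of a sheet is an incidence of one of its segments with a bigon or hexagon. An \emph{edge disc} for a segment $s$ is a disc in $Y$, bounded by $s$ and an arc on $\partial Y$, which apart from $s$ lies in the interior of a tetrahedron. A bigon gives an edge disc when pushed off its triangle.

We use two operations. A \emph{compression block} is a neighbourhood in $Y$ of a station together with a spot or a compressing disc inside a tetrahedron. A \emph{fold} is a neighbourhood in $Y$ of a station $F$, an edge disc attached to $F$, and the sheet containing its segment.

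Let us describe a fold. The sheet is an interval bundle over a graph. The bundle is trivial, since a M\"obius band with boundary on $F$ would give a projective plane in $S^3$. So the sheet thickens to $\sigma\times[0,1]$, with a planar surface $\sigma$ whose two copies $\sigma^\pm$ lie on $F$. The edge disc is attached over a boundary circle $c_0$ of $\sigma$ and determines a band in $F$ from $\sigma^+$ to $\sigma^-$. Let $N$ be the union of $\sigma^\pm$ and the band. Its complement in $F$ consists of one disc $E_0$ next to the band and two discs $E_c^\pm$ for each other boundary circle $c$ of $\sigma$. The new stations are
\begin{align*}
F_{c_0}=E_0\cup(\text{a disc}),\qquad F_c=E_c^+\cup(c\times[0,1])\cup E_c^- .
\end{align*}
They arise by pushing $F$ across the edge disc, then across the other segments along a maximal tree of the graph, and then compressing along the remaining rectangles. So the family stays extendable. Both operations preserve (a) and (b).

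An arc in a triangle is \emph{normal} if it joins different edges, and \emph{returning} otherwise.

\begin{lem}\label{peak}
Suppose that $Y$ has a hexagon but no spot or bigon. Then $Y$ contains a union $S$ of disjoint spheres, extendable together with the stations and meeting the triangles only in normal arcs, such that some segment of $Y$ cut along $S$ has an edge disc and lies in a sheet with a leg.
\end{lem}

\begin{proof}
Suppose not. Consider all unions $S$ of disjoint spheres in $Y$ that are extendable together with the stations. The \emph{weight} of $S$ is the number of its points on edges, and its \emph{pattern} is the system of its arcs in the triangles, circles being ignored. To \emph{reduce} $S$, compress away the circles and push $S$ across the bigon cut off by an innermost returning arc. On the pattern, this deletes two adjacent points of an edge and splices the arcs ending there.

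Fix a hexagon of $Y$ and one of its three sides on $\partial Y$. Reduce $S$ until all arcs are normal, and let $\beta(S)\in\mathbf Z/2$ count the arcs in the hexagon parallel to this side. We show by induction on $w$ that $\beta$ is well defined in weight at most $w$, and is invariant under isotopies in $Y$ that are transverse to $K$ and keep the weight at most $w$.

Two reductions at disjoint pairs of points commute, and two at the same pair give the same pattern. If the pairs share one point, the two discs meet only in this point. Near the two discs the edge is then a zigzag through a single disc of $S$, so the two results are isotopic in weight at most $w-2$. Hence $\beta$ is well defined.

In a generic isotopy, we can arrange that each tangency with an edge changes the pattern by a reduction or its inverse. The only other change of pattern is a saddle between two arcs in a triangle. Let $S_-$ and $S_+$ be the surfaces before and after the saddle, with their circles compressed away. Normal patterns are determined by their endpoints, so we may assume that $S_+$ has a returning arc. If $S_-$ and $S_+$ share an innermost returning arc, we reduce both and use induction. Otherwise all their innermost returning arcs take part in the saddle. Take an innermost bigon of $S_+$ and tilt it off the triangle, to the side where the saddle is already resolved. It becomes an edge disc $E$ for $S_-$.

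If $S_-$ also has an innermost bigon, it meets $E$ in exactly one point. The zigzag argument then gives $\beta(S_-)=\beta(S_+)$. If $S_-$ is normal, the sheet of $E$ has no leg by assumption. Reducing $S_+$ at the segments of this sheet, one after the other, leaves the pattern of $S_-$ without the sides of the rectangles of the sheet. These come in parallel pairs, so again $\beta(S_-)=\beta(S_+)$. This completes the induction.

The invariant $\beta$ is additive under disjoint union. Extend the stations to a sweepout. For each of its parts in $Y$, the sum of $\beta$ over the boundary spheres is zero: shrink a ball to a point in a tetrahedron, a cap to a point in an edge of $K$, and the $2$-handle of a junction into a tetrahedron. So the sum over the components of $\partial Y$, pushed into $Y$, is zero. But by the definition of $\beta$ this sum is one.
\end{proof}

We now proceed as follows. If $Y$ has a spot, we compress. Otherwise, if it has a bigon, we fold. Otherwise, if it has a hexagon, we add the spheres $S$ of Lemma~\ref{peak} as stations and fold at the given edge disc.

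To keep (a) in the last case, we first compress $S$ inside the tetrahedra until only discs remain, discarding closed components. In the tetrahedron containing the edge disc, we boundary-compress along that disc beforehand and restore the band afterwards. Then $S$ and the edge disc cut the balls of (a) into balls.

Each triangle contains at most one polygon that is not a rectangle. No operation increases the total number of segments of such polygons, and a fold lowers it by at least the number of its legs. So eventually only rectangles remain. We then compress inside the tetrahedra until each ball in (a) is a product between two discs. Now each $Y$ is a ball inside a tetrahedron or a product between two stations that is vertical with respect to the triangulation. These are the last blocks. Finally we extend the stations to a sweepout.

\step{Step 3: A diagram up to twisting.}

\begin{prop}\label{diagram}
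Let $R$ be a union of $|R|$ triangles of the triangulation that contains no edge of $K$. By twisting along curves disjoint from $R$, lying on nearby parallel copies of the stations, one can turn $K$ into a knot of crossing number $O(1+|R|)$.
\end{prop}

It is important that the sweepout does not depend on $R$.

A \emph{frame} on a punctured station $F$ is an embedded tree whose leaves are the punctures. There are $O(1)$ frames up to homeomorphism. Each identifies $F$ with a standard punctured sphere, up to isotopy and $O(1)$ choices, and we regard such a choice as part of the frame. The \emph{distance} between two frames is the length of a shortest braid word relating the identifications. Two frames are \emph{$m$-close} if they have distance at most $m$ after we apply to one of them Dehn twists along curves disjoint from $R$.

Let $G\supset F\cap R$ be a graph in $F-K$ with totally ordered edges. It may be disconnected. Its \emph{faces} are the components of $F-G$, and its \emph{dual tree} is the minimum spanning tree of the dual graph. The edges not used by the dual tree form the maximum spanning forest $H$ of $G$. A frame is \emph{adapted} to $G$ if it avoids $H$ and the vertices, and crosses every other edge at most once. Adapted frames exist, and they meet each face in a connected set. Subdividing an edge into two halves that are consecutive in the order does not affect them, up to isotopy.

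\begin{lem}\label{frames}
Let $G$ and $G'$ be ordered graphs in $F-K$.
\begin{enumerate}
\item If $G\supset F\cap R$, any two frames adapted to $G$ are $O(1)$-close.
\item If $G'$ arises from $G$ by adding, deleting or reordering one edge, then some frames adapted to $G$ and $G'$ have distance $O(1)$.
\item Let $G$ and $G'$ agree outside an unpunctured disc or annulus $A$, whose boundary misses them and $R$. Suppose that $G$ contains a core of $A$, or that $G'$ does not. Then every frame adapted to $G$ is $0$-close to one adapted to $G'$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) An edge outside $H$ closes up to a cycle with edges of $H$, and an adapted frame crosses the edge exactly if this cycle separates punctures. So both frames cross the same edges, and we may assume that they do so at the same points. In each face that they visit, the boundary components that they do not cross bound unpunctured discs. Fill these in. All but $O(1)$ of the visited faces become discs or annuli that are crossed in one arc. There the frames agree after isotopy and twisting. In each remaining face there are $O(1)$ possible trees up to the pure mapping class group, which is generated by Dehn twists.

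(2) By symmetry assume that an edge is deleted or reordered. The new forest contains at most one edge not in $H$. If a frame adapted to $G$ crosses it, cut the frame there. Reconnect the two halves by an arc following a shortest path between them in the new dual tree, and prune. Both frames lie in the union of the old frame and one arc, which leaves $O(1)$ configurations.

(3) Deleting whole components of a graph keeps a frame adapted. If $G'$ contains no core, its components in $A$ lie in discs, and we push the frame off these discs. If $G$ contains a core, then some core consists of one edge and a path in $H$, and the frame crosses it at most once. Stretching a neighbourhood of this core over $A$, we arrange that the frame meets $A$ in at most one spanning arc. Replace this arc by one that follows the dual tree of $G'$. The two arcs differ by twists along $\partial A$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{diagram}]
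Put $G(F)=F\cap R$. Its edges are arcs and circles in triangles. Order them first by the triangle, then by the pair of sides that they join, and then by their position along a side. In this order the two arcs of a rectangle are consecutive whenever both lie on $F$.

Absorb each ball that is bounded by an unpunctured station and misses $K$ into the adjacent block. The blocks that remain form a tree. Call a block \emph{idle} if it has two punctured boundary spheres, contains no cap, and is neither a fold with a leg in $R$ nor a compression along a spot in $R$. Only $O(1)$ blocks contain a cap or have more than two punctured boundary spheres. The folds have at most $3|R|$ legs in $R$ in total, and at most $|R|$ spots lie in $R$. So $O(1+|R|)$ blocks are not idle.

\textit{Case 1: A block that is not idle.} Let $\ell$ be its number of legs in $R$. We find frames on its boundary spheres $F$ such that the framed block belongs to a list of $O(1)$ models. Each frame will be adapted to a graph containing $G(F)$ and obtained from it by $O(1+\ell)$ changes as in Lemma~\ref{frames}(2).

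For the first block there is nothing to do. For a compression block, add the compressing curve to the graph if necessary. An adapted frame crosses it at most once and induces adapted frames on the two new spheres.

Consider a fold. The boundary of $N$ crosses $G(F)$ in $2\ell$ points. Choose a \emph{gate} on each boundary circle of $N$, that is, a point off $G(F)$. The gates on $\partial E_c^\pm$ are to correspond to each other, and the gate on $\partial E_0$ is to lie on a side of the band. Add as new edges all arcs of $\partial N$ between consecutive crossing points that contain no gate. Put them at the top of the order. Put the parts of the subdivided edges next, ordered alike in $\sigma^+$ and $\sigma^-$. Make the same changes along the copies of the discs $E_0,E_c^\pm$ in the new stations.

The new edges form a forest at the top of the order, so the dual tree does not use them. Without them, the dual graph consists of the dual graphs of $\sigma^+$, of $\sigma^-$ and of the discs, joined at single vertices in a treelike way. So the dual tree is the union of their minimum spanning trees. The natural map $\sigma^+\to\sigma^-$ preserves the order of the edges, hence it matches the two trees.

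In each punctured disc choose an adapted tree joining the punctures to the gate. In $\sigma$ choose an adapted tree $\tau$ joining the foot of the band, the gates of these discs, and the points over which segments of $K$ lie. After pruning, the trees in the discs and the two copies of $\tau$, connected through the band, give an adapted frame on $F$. On $F_c$ we join the trees in $E_c^\pm$ by the vertical arc at the gate, and on $F_{c_0}$ we use the tree in $E_0$. The absorbed balls fill all but $O(1)$ holes of $\sigma$. So the framed block has $O(1)$ possible types.

\textit{Case 2: A maximal run of idle blocks.} The run is a product with vertical strands, so we can identify its stations. We carry an adapted frame from the first station to the last. Across a product block the ordered graph does not change. Across any other idle block, from $F$ to $F'$ say, it changes only inside an unpunctured disc or annulus $A$ whose boundary misses $R$. If $A$ lies in an unpunctured disc, we enlarge it to a disc.

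Call an isotopy class of noncontractible curves in $F-K$ \emph{present} on $F$ if some component of $G(F)$ lies in an unpunctured annulus and contains a curve of this class. If the core of $A$ is present on $F$, we enlarge $A$ to contain that component. So Lemma~\ref{frames}(3) carries the frame across at no cost, unless a class is present on $F'$ but not on $F$. In that case we first add the core to the graph, at cost $O(1)$.

This happens only $O(1)$ times in the run. Indeed, outside the absorbed balls $R$ meets the run in an interval bundle. So a component that makes a class present can be followed through parallel copies, from station to station, until it reaches an end of the run. It cannot enter an absorbed ball, as the class is noncontractible. A class present on $F'$ but not on $F$ is therefore present on all later stations. But only $O(1)$ classes are present on the last one.

By Lemma~\ref{frames}(1) and (2), the frames of the two cases are connected by $O(1+|R|)$ steps in total, each between $O(1)$-close frames. Perform all the twists that occur, on successive parallel copies of the stations. The resulting knot is a treelike union of $O(1+|R|)$ models, glued by braids of total length $O(1+|R|)$. Fix a diagram of each model in a sphere with holes. Joining these diagrams by the braids proves the proposition.
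\end{proof}

\step{Step 4: Twists that do not change the knot.}
In this step $K$ is any knot with a sweepout. A \emph{region} is a compact connected $3$-dimensional submanifold bounded by spheres transverse to $K$. It is simply connected. Levels are taken in general position with respect to the regions considered.

A \emph{piece} of a region $\Omega$ is a component of $F\cap\Omega$ for a level $F$. Its \emph{ends} are its boundary curves and punctures, a puncture being identified with a meridian. A cycle is \emph{even} or \emph{odd} according to its linking number with $K$. A piece is \emph{thin} if it has at most two odd ends. A curve on $F$ is \emph{essential} if it bounds no unpunctured disc in $F$. The class of a simple closed curve in $H_1(F-K)$ is just the partition of the punctures that it defines. This has the following consequences.
\begin{itemize}
\item[(F1)] Disjoint essential curves of the same class are parallel. A family of disjoint curves has at most $4b$ essential classes.
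\item[(F2)] If $e,e_1,\dots,e_k$ are disjoint curves and $[e]$ is in the span of the $[e_i]$, then $e$ is in the normal closure of the $e_i$. Indeed, the component of $F-\bigcup e_i$ containing $e$ has all its punctures on one side of $e$.
\item[(F3)] If every even cycle in a piece $Z$ is homologous to a sum of even curves disjoint from $Z$, then $Z$ is thin. Indeed, suppose that $g_1,g_2,g_3$ are odd ends. A sum of such curves is represented by a set of punctures with an even number behind each $g_i$. Neither set of the partition $[g_1+g_2]$ has this property.
\item[(F4)] A connected subsurface of a thin piece is thin. One side of each simple closed curve in a thin piece contains at most one odd end.
\end{itemize}
When a curve $g$ on a level is given, we consider only levels that miss $g$, and we call a loop \emph{trivial} if it is null-homotopic in $S^3-K-g$.

\begin{lem}\label{harmless}
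Let $g$ lie in the interior of a region $\Omega$. Suppose that all pieces of $\Omega$ are thin and that all their even ends are trivial. Then twisting along $g$ does not change the knot type.
\end{lem}

\begin{proof}
The sweepout foliates $\partial\Omega$ by circles, with centres and saddles. Move an odd circle into one of the discs that it bounds in $\partial\Omega$. At a saddle, one of the other two circles is even and hence trivial, so we can continue with the odd one. Eventually we reach a puncture, beyond which the circles are even. So every odd end is homotopic to a meridian in $S^3-K-g$.

By (F4), the copy of $g$ on a nearby level is trivial or homotopic to a meridian. By Dehn's lemma or (SW), $g$ bounds a disc that meets $K$ at most once. Twisting along $g$ is a full twist across this disc, and it does not change the knot type.
\end{proof}

Disjoint regions $\Omega_i$ are \emph{independent} if $K\cap\Omega_i\subset T_i$ for pairwise disjoint sets $T_i\subset K$ of the following form. Either $T_i$ is an arc, or it consists of two arcs that both cross one boundary sphere of $\Omega_i$ an odd number of times. For balls we always require a single arc.

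An even cycle in $\Omega_i-K$ then bounds a chain that misses $K$ and lies in the union of $\Omega_i$ with a thin neighbourhood of $T_i$. To see this, take any chain in $\Omega_i$ bounded by the cycle, add the boundary sphere if necessary, and remove the punctures in pairs by tubes along $T_i$.

\begin{lem}\label{ramsey}
There is $n_0=n_0(b)$ with the following property. Let $\Omega_1,\dots,\Omega_{n_0}$ be independent, and let $Z_i$ be a piece of $\Omega_i$ on a level $F_i$. Then for some $j$, every even cycle in $Z_j$ is homologous in $F_j-K$ to a sum of even curves, each parallel to curves on the boundaries of three of the other regions. In particular $Z_j$ is thin.
\end{lem}

\begin{proof}
If some $F_i$ is unpunctured there is nothing to prove. So after passing to a subfamily and moving the levels slightly, we may assume that they are distinct, lie in one phase and are numbered in order. We identify the groups $H_1(F_i-K)$.

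For a level $F$, sort the essential curves of $F\cap\bigcup\partial\Omega_i$ into parallel families. Call $j$ \emph{exceptional} for $F$ if $F$ meets $T_j$, or if $\partial\Omega_j$ contains one of the two outermost curves of a family. At most $10b$ indices are exceptional for $F$. Let $V(i,j)$ be the set of classes of the even curves of $F_i\cap\partial\Omega_j$.

Colour a pair $i<j$ by $V(i,j)$, by $V(j,i)$, and by whether each index is exceptional for the level of the other. By Ramsey's theorem we may pass to $10b+8$ indices on which the colour is constant. Then no index is exceptional for the level of another. Renumber, take $j=4$, and let $W$ be the product between $F_3$ and $F_5$.

Let $z$ be an even cycle in $Z_4$, and let $X$ be a chain bounded by $z$ as above. The chain $X\cap W$ gives
\begin{align*}
[z]=\sum_A[X\cap A]\quad\text{in }H_1(W-K),
\end{align*}
where $A$ runs over the components of $(F_3\cup F_5)-\bigcup_{i\neq4}\Omega_i$ that meet $\Omega_4$. Each $A$ separates the simply connected component of $S^3-\bigcup_{i\ne4}\Omega_i$ that contains $X$, and $Z_4$ lies on one side. The part of $X$ on the other side is bounded by $X\cap A$ and misses $K$. Hence $X\cap A$ is even.

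The cycle $X\cap A$ lies in $\Omega_4$, so it is homologous to a sum of curves of $A\cap\partial\Omega_4$. Since $4$ is not exceptional, an essential one among them lies between parallel curves that belong to other regions. So all the essential ones are parallel. Therefore $[X\cap A]$ is zero or belongs to $V(3,4)\cup V(5,4)$. Finally
\begin{align*}
V(3,4)&=V(4,5)=V(4,6)=V(4,7),\\
V(5,4)&=V(4,3)=V(4,2)=V(4,1).
\end{align*}
This proves the first claim, and the second follows from (F3).
\end{proof}

The next two lemmas provide trivial curves.

\begin{lem}\label{three}
Let an even curve $e$ on a level $F$ be parallel to curves on the boundaries of three independent balls $B_1,B_2,B_3$. If $g$ misses these boundaries, then $e$ is trivial.
\end{lem}

\begin{proof}
Assume that $e$ is essential, and take an annulus $A\subset F-K$ containing the three curves, with boundary off the spheres $\partial B_i$. Surger the spheres along their inessential curves of intersection with $A$, and pass to innermost discs. We get disjoint discs $E_1,E_2,E_3$ that miss $g$, meet $A$ exactly in their boundaries, and satisfy $E_i\cap K\subset T_i$. Their boundaries are cores of $A$, and we number them in their order along $A$.

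The discs $E_1,E_3$ and the annulus between them bound a ball containing $E_2$. If all three discs met $K$, the strand of $K$ in this ball that contains $T_2$ would run from $E_1$ to $E_3$. It would cross $E_2$ an odd number of times, and $e$ would be odd. So one of the discs misses $K$.
\end{proof}

A \emph{chain of balls} is a sequence $B_0\supset B_1\supset\cdots$ with disjoint boundaries, such that $K\cap B_{i+1}$ is nonempty and lies in a single arc $J_i$ of $K\cap B_i$. The shell between $\partial B_i$ and $\partial B_k$, for $0<i<k$, meets $K$ only in the two arcs of $J_{i-1}-J_k$, slightly extended. So such shells are independent if they are at least two steps apart.

\begin{lem}\label{nested}
There is $m=m(b)$ with the following property. Let $B_0\supset\dots\supset B_m$ be a chain of balls, and let $g$ miss the shell between $\partial B_0$ and $\partial B_m$. If an even curve of $F\cap\partial B_0$ is parallel on the level $F$ to a curve of $F\cap\partial B_m$, then it is trivial.
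\end{lem}

\begin{proof}
Let $\Sigma_r$ be the shell between $\partial B_{5r}$ and $\partial B_{5r+4}$, and let $S_r=\partial B_{5r+2}$. The punctures of $S_r$ lie on two arcs $x,y$ of $K$ inside $\Sigma_r$, an odd number on each. Call a level \emph{plain} in $\Sigma_r$ if each of its pieces there has no puncture and at most two essential ends. A level is plain in all but at most $4b$ shells.

A \emph{tube} is a piece of a plain level with an essential end on each boundary sphere of $\Sigma_r$. For any piece $A$ of a plain level, $A\cap S_r$ is homologous to an essential end if $A$ is a tube, and to zero otherwise. A tube separates $\Sigma_r$, and its essential ends are even exactly if $x$ and $y$ lie on the same side. In that case let $U(A)$ be the other side. A tube $A'\subset U(A)$ is again even, with $U(A')\subsetneq U(A)$.

By an \emph{event} we mean $g$, a singular point of the sweepout, a point of $K$ on some $\partial B_i$, or a tangency of some $\partial B_i$ with a leaf. Choose a finite set of levels that includes $F$, such that each complementary component contains at most one event. We use only these levels.

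Suppose that the given curve is not trivial. Then $F$ has a nontrivial even tube in every shell in which it is plain. In each such shell choose a nontrivial even tube $A_r$ with $U(A_r)$ minimal, and let $F_r$ be its level. Let $P_r\subset H_1(F_r-K)$ be spanned by the trivial curves of $F_r\cap\bigcup\partial B_i$. If $m$ is large, there are more than $12b+1$ indices $r$ that share the following data: the phase of $F_r$, the side of $F_r$ on which $U(A_r)$ starts, the class $[A_r]$ of an essential end, and the space $P_r$. Keep only these indices. Let $F_s$ be the furthest of their levels in the direction of the common side.

Suppose that $F_r\neq F_s$ and that $F_s$ is plain in $\Sigma_r$. Let $W$ be the product between the two levels. The surface $S_r\cap U(A_r)\cap W$ misses $K$. It shows that $[A_r]$ is a sum of classes of tubes of $F_r$ and $F_s$ inside $U(A_r)$. These tubes are trivial by minimality. Hence
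\begin{align*}
[A_s]=[A_r]\in P_r+P_s=P_s,
\end{align*}
and $A_s$ is trivial by (F2). This is a contradiction.

So $F_r=F_s$ for all but $4b$ of the indices. The complementary component adjacent to $F_s$ on the common side has at most two other boundary levels. Choose $r$ with $F_r=F_s$ such that these levels are plain in $\Sigma_r$, and such that the event of the component is not in $\Sigma_r$. Then $A_r$ can be pushed across the component to a parallel tube in $U(A_r)$. This tube is nontrivial, which contradicts minimality.
\end{proof}

\step{Step 5: Boxes.}
Let $\gamma$ be a rectifiable representative of a nontrivial tame knot, of distortion at most $D$, where $D\geq 3$. Scale it to diameter $1/2$ and place it inside a box $Q_0$ with sides $1,2,4$. Put $r_j=2^{-j}$.

We construct boxes of \emph{depth} $j$ with sides in $[r_j,2r_j]$, $[2r_j,4r_j]$ and $[4r_j,8r_j]$. To subdivide such a box $Q$, cut its third side, of length $s$, into $\lfloor 3s/2r_j\rfloor$ equal parts by parallel \emph{walls}. Each wall may be moved by up to $2r_j/25$, and the \emph{children} of $Q$ still have the required shape.

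The set $\gamma\cap Q$ has length $O(Dr_j)$. We choose the walls one at a time, in order of depth. By averaging, each wall of $Q$ can be chosen to have $O(\operatorname{length}(\gamma\cap Q)/r_j)=O(D)$ punctures, at all of which $\gamma$ passes from one side to the other. Only $O(1)$ earlier walls come within $r_j$ of $Q$. So we can also keep the new wall at distance more than $\varepsilon r_j/D$ from all earlier punctures, with an absolute constant $\varepsilon\in(0,1)$. We obtain the following properties at depth $j$.
\begin{itemize}
\item[(P1)] Two points of $\gamma$ in one box have distance at most $10Dr_j$ along $\gamma$.
\item[(P2)] An arc of length $O(Dr_j)$ meets $O(D)$ boxes, and the walls of these boxes have $O(D)$ punctures in total.
\item[(P3)] An arc of length at most $\varepsilon r_j/D$ lies in one box or in two adjacent boxes.
\end{itemize}
For (P3), note that the arc cannot meet two different walls, and that no later wall separates two of its punctures on the same wall.

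Write $\gamma=f(K_0)$ with a polygon $K_0$ and a homeomorphism $f$ of $S^3$. Let $V_0$ be a regular neighbourhood of $K_0$. We stop at a depth $n$ at which all boxes meeting $\gamma$ lie in the interior of $f(V_0)$.

We replace $\gamma$ by a polygon with the same punctures. Around each puncture take a tiny ball $U$ that meets the walls in a flat disc $d$. Shrinking $\partial d$ towards the puncture shows that it is homotopic in $U-\gamma$ to a meridian. The same holds for $f'(K_0)$ if $f'$ is a close PL approximation of $f$, which exists by Moise's theorem. By (SW), $\partial d$ bounds a disc in $U$ that meets $f'(K_0)$ once. We move this disc to $d$ by a homeomorphism supported in $U$.

The resulting polygon $K$ has the knot type of $\gamma$ and crosses the walls at the same points in the same order. It is the core of a solid torus $V=f'(V_0)$ that contains all boxes of depth $n$ meeting $K$. We give each arc of $K$ between consecutive punctures the length of the corresponding arc of $\gamma$. Then (P1)--(P3) hold for $K$.

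Next we build the triangulation. Suppose that the intersection of two boxes of the same depth contains $k\geq1$ punctures. Their \emph{window} is the bounding rectangle of these punctures, enlarged by $k\eta$ in each direction, for a fixed tiny $\eta>0$. Two windows are equal or disjoint, or one lies in the interior of the other. A wall with $k$ punctures carries fewer than $2k$ different windows, counting all depths.

Let $B(Q)\subset Q$ be the ball obtained by pushing $\partial Q$ slightly inwards, except on the windows of $Q$. We push children further than their parents, and so little that $K\cap B(Q)=K\cap Q$. Two balls of the same depth meet only in a common window. Let $M(Q)$ be the closure of the complement in $B(Q)$ of the balls of its children. It misses $K$.

Triangulate each $\partial Q$ minus its windows, and each window minus the smaller windows in it, by straight triangles. As vertices use only corners and, in minimal windows, the punctures. Transfer these triangulations to the spheres $\partial B(Q)$. A box has $O(1)$ children and neighbours, so $M(Q)$ with its triangulated boundary is determined by an arrangement of $O(1)$ straight triangles. There are $O(1)$ types of these, so $M(Q)$ has a triangulation of size $O(1)$ extending that of its boundary. The same holds for the outside of $B(Q_0)$. The windows in a wall with $k$ punctures contain $O(k)$ triangles. Finally, triangulate the balls of depth $n$ in any way that puts $K$ into the $1$-skeleton.

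\step{Step 6: The choice of $R$.}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $K$ be nontrivial and $D=2\delta(K)$. Take the triangulation of Step 5 and its sweepout from Step 2. We first show that only $O(D)$ boxes matter at each depth, and then that only $O(\log D)$ depths matter.

\textit{Good and bad boxes.} Call $Q_0$ \emph{bad}, and call the children of bad boxes \emph{active}. An active box $Q$ is \emph{good} if it misses $K$ or if the following holds. Every even cycle in a piece of $B(Q)$ is homologous, in its punctured level, to a sum of even curves, each parallel to curves on the boundaries of three balls $B(Q')$. Here the three boxes $Q'$ are active, have the depth of $Q$, and give an independent family of balls together with $Q$. The other active boxes are \emph{bad}.

Let $\mathcal U_j$ be the part of $K$ in bad boxes of depth $j$. These sets decrease with $j$. By Lemma~\ref{ramsey}, no $n_0$ bad boxes of the same depth have independent balls. So by (P1) there are at most $n_0$ points of $\mathcal U_j$, the \emph{centres} of depth $j$, such that $\mathcal U_j$ lies within distance $30Dr_j$ of them along $K$.

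\emph{Mark} a box of depth $j$ if it meets $K$ within distance $r_j$ of $\mathcal U_j$ along $K$. Bad boxes are marked, and so are parents of marked boxes. By (P2),
\begin{equation}\label{count}
\begin{gathered}
\text{each depth has $O(D)$ marked boxes,}\\
\text{with $O(D)$ punctures on their walls.}
\end{gathered}
\end{equation}

\textit{A tree of balls.} Choose an integer $L=O(\log D)$ with $2^L\geq10^3D^2/\varepsilon$, and put $\Lambda=10n_0^2L$. Let $i\geq1$ and $i\Lambda\leq n$. There is a depth $j$ in $[(i-1)\Lambda+L,\,i\Lambda-L]$ such that no distance along $K$ between centres of depth $i\Lambda$ lies in $[r_{j+L},r_{j-L}]$. So these centres fall into clusters of diameter less than $r_{j+L}$, more than $r_{j-L}$ apart.

For each cluster, let $I$ be the arc of points within $100Dr_{j+L}$ of it. By (P3), $I$ lies in one or two boxes of depth $j$, which are marked. The union of their balls is a ball, since two of them meet in a single window. Call it a \emph{node} of generation $i$. By (P1), the nodes of one generation are disjoint. Every marked box of depth at least $i\Lambda$, and every node of generation $i+1$, meets $K$ only inside one of the arcs $I$. Its ball therefore lies in the corresponding node.

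With $S^3$ as root, the nodes form a tree with at most $n_0$ nodes in each generation. The \emph{cell} of a node is the closure of the node minus its children.

The boundaries of nested nodes can meet only along the boundary of a window. Fix a neighbourhood $\mathcal N$ of all window boundaries that misses $K$ and meets the stations in small discs. We make the boundaries of the nodes disjoint by a perturbation inside $\mathcal N$, and use the perturbed nodes whenever we apply Step 4. Descending paths below the root are then chains of balls, and the cells of a subtree form a region.

Call a subtree \emph{fat} if its region has a piece that is not thin. We claim that a family of pairwise disjoint fat subtrees has $O(1)$ members. Let $\varphi(v)$ count the members contained in the branch at the node $v$. Descend from the root, always to a child $v'$ with largest $\varphi$. Then $\varphi(v')\geq(\varphi(v)-1)/n_0$, so for a large family $\varphi$ takes many values on the way. Whenever it drops by at least two, the shell between the two nodes contains the region of a member, since at most one member contains the lower node. By (F4) this shell has a piece that is not thin. For a large family we get $n_0$ independent shells of this kind, which contradicts Lemma~\ref{ramsey}.

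If a family of subtrees of a tree has at most $k$ pairwise disjoint members, then some $k$ nodes meet all members. So there are $O(1)$ \emph{special} nodes that meet all fat subtrees. We include the root among them. Call a node \emph{near} if it lies within distance $\rho$ of a special node, where $\rho=\rho(b)$ is a large constant. There are $O(1)$ near nodes.

\textit{The set $R$.} The following subcomplexes are called \emph{wild}:
\begin{itemize}
\item for each component of the forest of nodes that are not near, the union of its cells;
\item outside these, the balls $B(Q)$ where $Q$ is an unmarked child of a marked box, or a marked box of depth $n$.
\end{itemize}
Let $R$ consist of the triangles that are not interior to a wild subcomplex. It contains no edge of $K$ and lies in the cells of the near nodes.

Consider a triangle of $R$ in the cell of a near node of generation $i$. Apart from $O(1)$ triangles outside $B(Q_0)$, there are two possibilities. It may lie in a window of a box of the node, and these windows lie on $O(1)$ walls with $O(D)$ punctures each. Or it lies in $M(Q)$ or in a window on a wall of $Q$, for a marked box $Q$ of depth between $(i-1)\Lambda$ and $(i+1)\Lambda$. So \eqref{count} gives
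\begin{align*}
|R|=O(D\Lambda)=O(D\log D).
\end{align*}

By Proposition~\ref{diagram}, twisting turns $K$ into a knot $K'$ with $c(K')=O(D\log D)$. Each twisting curve lies in the interior of a tetrahedron or of a wild subcomplex, and we may assume that it misses $\mathcal N$. In particular it misses the boundaries of the cells of near nodes. We perform the twists in the order of the following four cases.

\textit{Case 1: Curves in wild balls of depth $n$ that meet $K$.} These twists change $K$ only inside disjoint balls in $V$. The result $K''$ lies in $V$ with winding number one. So it has the type of $K$ or is a satellite with companion $K$, and $c(K)\leq10^{13}c(K'')$ by (La).

\textit{Case 2: Curves in open tetrahedra or in wild balls that miss $K$.} These lie in balls disjoint from the knot, so the twists do not change its type.

\textit{Case 3: Curves in the remaining wild balls.} Such a curve $g$ lies in $B(Q)$ for a good box $Q$. All earlier twisting curves miss the boundaries of the balls of active boxes, so $Q$ is still good for the current knot. By (F3) the pieces of $B(Q)$ are thin. By Lemma~\ref{three} and (F2) their even ends are trivial. By Lemma~\ref{harmless} the twist does not change the knot type.

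\textit{Case 4: Curves in a wild union of cells $\Omega$.} Let $g$ be such a curve and $F$ a level. The path from a special node to $\Omega$ passes through $\rho$ near nodes, so it contains a chain of at least $\rho/2-1$ balls. For large $\rho$ this chain contains $4b+1$ disjoint stretches of $2m$ steps, with $m$ from Lemma~\ref{nested}. In the shell of one stretch, $F$ has no puncture and no piece with three essential ends. Every essential curve of $F$ on the middle sphere of this stretch is then parallel to a curve on its first or last sphere. By Lemma~\ref{nested}, all even curves of $F$ on the middle sphere are trivial.

Choose such a sphere for each special node, and let $\Omega'\supset\Omega$ be the region that these spheres cut out. Its subtree contains no special node, so its pieces are thin. The earlier twists have not changed this, since they miss $\partial\Omega'$. The even ends of the pieces of $F\cap\Omega'$ are trivial. By (F4), the pieces of $F\cap\Omega$ are thin and have trivial even ends as well. As $F$ was arbitrary, Lemma~\ref{harmless} shows that the twist does not change the knot type.

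We conclude that $K'$ and $K''$ have the same type. Hence
\begin{align*}
c(K)\leq10^{13}c(K')=O(D\log D),
\end{align*}
which proves the theorem.
\end{proof}

The constant $C_b$ obtained in this way comes from Ramsey's theorem and is very large. In particular the proof does not decide the second part of Studer's question, whether $\delta(T_{2,q})\sim\frac{\pi}{2}\frac{q}{\log q}$. Sums of trefoils only force $C_b$ to grow linearly in $b$. This suggests the following.

\begin{question}
Does Theorem~\ref{main} hold with $C_b$ equal to an absolute constant times $b$?
\end{question}

\end{document}
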